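# The Plefka Expansion of Heterogeneous Ising Models at Every Temperature, with Sharp Remainder, and Applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the accuracy of the mean-field approximation, and of each of its higher-order corrections, for Ising models with arbitrary couplings and fields. For $n$ spins with coupling matrix $J$, the Plefka expansion truncated at order $p$ gives the free energy up to $C_p\,t\log(2+n/t)$, where $t=\operatorname{Tr}|J|^{p+1}$. No condition on temperature, signs or geometry is imposed. For $1\ll t\ll n$, the worst-case error is $(\frac12+o(1))\,t\log(n/t)$. For the naive mean-field approximation ($p=1$), the best general bound was $O(\sqrt{nt})$. The proof uses a stochastic control problem whose solution splits into a diagonal part and corrections in Schatten ideals. We apply the result to graphs of large degree and to the $1/d$ expansion on the cubic lattice.

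## 1 Introduction

**Literature: the naive mean-field approximation.** Given a symmetric $n\times n$ matrix $J$ and $h\in\mathbb R^n$, the Ising partition function is
$$Z(J,h)=\sum_{x\in\{-1,1\}^n}\exp\big(\tfrac12x\cdot Jx+h\cdot x\big).$$
The naive mean-field approximation $F_1$ of $\log Z$ restricts the Gibbs variational principle to product measures. It is a basic tool of statistical physics and variational inference. Its error is the smallest relative entropy of a product measure with respect to the Gibbs measure.

Write $\|J\|_r$ for the Schatten norms, so that $\|J\|_2$ is the Hilbert–Schmidt norm. Building on [9], Basak and Mukherjee [2] proved that the error is $o(n)$ when $\|J\|_2^2=o(n)$. The bound $O(n^{2/3}\|J\|_2^{2/3})$ was obtained in [18] up to a logarithm, and in [19] without it. Eldan [14] gave bounds in terms of the whole spectrum, and Augeri [1] obtained $O(\sqrt n\,\|J\|_2)$.

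These estimates have the right order when $\|J\|_2^2$ is comparable to $n$. To our knowledge, the right order has remained unknown in the regime $\|J\|_2^2\ll n$ where the approximation is useful. Errors of order $\|J\|_2^2$ are known under additional structure: strong log-concavity for continuous spins [21], high temperature [22], ferromagnets on nearly regular graphs [11], or reflection positivity [5]. See [4] for recent high-temperature results on inhomogeneous random graphs.

**Literature: corrections to mean-field theory.** Plefka [24] proposed to expand the free energy at fixed magnetizations in powers of $J$, and then to optimize over the magnetizations. Order one gives $F_1$, and order two gives the functional of Thouless, Anderson and Palmer (TAP) [25]. Georges and Yedidia [17] computed further terms and derived formal $1/d$ expansions from them.

Although it comes from a Taylor series at $J=0$, this procedure is routinely used at low temperature. The rigorous results we know concern particular models, such as random mean-field spin glasses [10, 16] and long-range ferromagnets [8]. We know of no error bound beyond order one that covers general couplings at all temperatures.

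**Literature: heterogeneous mean-field control.** De Feo and Mekkaoui [12] solve linear-quadratic control problems for heterogeneous populations with common noise. Their backward stochastic Riccati system is triangular. Decoupled equations, one for each agent, are solved first, and the interaction then enters through a Hilbert–Schmidt correction. A *fundamental relation* for the cost gives an a priori bound in operator norm, and the ideal property turns this bound into Hilbert–Schmidt estimates. We borrow this scheme, though we use none of their theorems.

**Our theoretical contributions.** Let $F_p(J,h)$ be the Plefka approximation of order $p$ (Definition 3.2), and put $q=p+1$. We prove (Theorem 4.10) that, for all $n,J,h$ and $\varepsilon\in(0,\frac14]$,
$$-C_p\|J\|_q^q\le\log Z-F_p\le C_p\,\varepsilon^{-q}\|J\|_q^q+\frac k2\log\Big(1+\frac nk\Big),\tag{1.1}$$
where $k$ is the number of eigenvalues of $J$ larger than $1-\varepsilon$. The resulting worst-case bound is optimal at every order, including its leading constant (Theorem 4.11):
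$$\sup_{\|J\|_q^q\le t,\ h\in\mathbb R^n}|\log Z-F_p|=\Big(\frac12+o(1)\Big)\,t\log\frac nt\qquad\text{as }t\to\infty,\ \frac nt\to\infty .$$
The case $p=1$ settles the question of the worst-case naive mean-field error in this regime.

The main step is a Taylor estimate with remainder $C_p\|J\|_q^q$, uniform in $n$ and in the magnetizations, when $J$ has small operator norm (Theorem 4.8). We write the free energy at fixed magnetizations through a control problem whose terminal reward has a decoupled part and a quadratic interaction. We solve the decoupled problem and then construct corrections, the $j$-th of which is estimated in the Schatten ideal of exponent $q/j$.

Two features make these estimates close. First, fixing the magnetizations keeps every correction centered, so its coordinates are controlled by its Malliavin derivative. This step requires exponents of at least $2$. Second, the loss in reward is quadratic in the defect of the control, so corrections of order $j\le q/2$ suffice. The second feature is the principle behind Wigner's rule in perturbation theory.

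The passage to general $J$ uses known devices. The separation of large eigenvalues from the bulk appears in [20]. We remove them by Eldan's decomposition [14], in the Gaussian-channel form of [13].

**Applications in statistical mechanics.** On graphs of degree at most $\Delta$ with couplings $O(1/\Delta)$, the mean-field error per site is $O(\Delta^{-1}\log\Delta)$. This rate is optimal and improves the rate $\Delta^{-1/2}$ given by [1]. On the $d$-dimensional cubic lattice, $F_p$ has error $O(d^{-(p+1)/2})$ per site, for arbitrary signs and fields and at every temperature.

**Outline of the paper.** Section 2 fixes notation and Section 3 defines the expansion. Section 4 studies the control problem and proves (1.1). Section 5 contains the applications. Two proofs are given in the appendices.

## 2 Notations

- For a matrix $B$, $\|B\|_r$ is the $\ell^r$ norm of its singular values, and $\|B\|=\|B\|_\infty$. The order on symmetric matrices is $\preceq$. For a probability measure $\mu$ on $\{-1,1\}^n$, $\operatorname{Ent}(\mu)$ is its Shannon entropy and $\operatorname{Cov}\mu$ its covariance matrix.

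- $W$ is the canonical $n$-dimensional Brownian motion on $[0,1]$, and $\mathbb E_s$ is conditional expectation at time $s$. For a random vector $\zeta$ and a matrix process $B$, not necessarily adapted, set
$$|\zeta|_r=\Big(\sum_i\mathbb E|\zeta_i|^r\Big)^{1/r},\qquad [B]_r=\Big(\mathbb E\int_0^1\|B_s\|_r^r\,ds\Big)^{1/r},\qquad [B]_\infty=\operatorname{ess\,sup}\|B_s\|.$$
Then $[\operatorname{diag}\zeta]_r=|\zeta|_r$, and $[BB']_r\le[B]_{r'}[B']_{r''}$ when $1/r=1/r'+1/r''$.

- $\mathbb D$ is the space of random vectors whose coordinates lie in every Malliavin space $\mathbb D^{1,r}$, $r<\infty$; see [23]. The $i$-th row of the matrix $D_s\zeta$ is the Malliavin derivative of $\zeta_i$. For centered $\zeta\in\mathbb D$, the Clark–Ocone formula reads $\zeta=\int_0^1\mathbb E_s[D_s\zeta]\,dW_s$. It implies
$$|\zeta|_r\le C_r[D\zeta]_r,\qquad 2\le r<\infty.\tag{2.1}$$
Indeed, the Burkholder–Davis–Gundy and Jensen inequalities give $\mathbb E|\zeta_i|^r\le C_r^r\,\mathbb E\int_0^1|D_s\zeta_i|^rds$, and $\sum_i(BB^\top)_{ii}^{r/2}\le\|B\|_r^r$ for $r\ge2$. By Itô's isometry and Hölder's inequality, it also implies
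$$|\mathbb E[\zeta\cdot B\zeta']|\le[D\zeta]_r\,\|B\|_{r'}\,[D\zeta']_{r''},\qquad \tfrac1r+\tfrac1{r'}+\tfrac1{r''}=1,\tag{2.2}$$
for centered $\zeta,\zeta'\in\mathbb D$ and deterministic $B$.

- We put $P\zeta=\int_0^1\mathbb E_s\zeta\,ds$. This operator preserves expectations, and $D_sP\zeta=\int_s^1\mathbb E_{s'}[D_s\zeta]\,ds'$. Hence
$$|P\zeta|_r\le|\zeta|_r,\qquad[DP\zeta]_r\le[D\zeta]_r,\qquad\mathbb E\int_0^1|\mathbb E_s\zeta|^2ds=\mathbb E[\zeta\cdot P\zeta].\tag{2.3}$$

- We fix an integer $p\ge1$ and put $q=p+1$. Unless stated otherwise, constants $C$ depend only on $p$ and on the integrability exponent under consideration.

## 3 Problem formulation

**Free energy at fixed magnetizations.** Let $\mu_{J,h}$ be the Gibbs measure with partition function $Z(J,h)$. The diagonal of $J$ is arbitrary. For $m\in(-1,1)^n$, put $v_i=1-m_i^2$ and
$$S(m,J)=\max\big\{\operatorname{Ent}(\mu)+\tfrac12\operatorname{Tr}(J\operatorname{Cov}\mu):\ \mu\text{ has mean }m\big\}.\tag{3.1}$$
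The Gibbs variational principle gives
$$\log Z(J,h)=\sup_{m\in(-1,1)^n}\big\{h\cdot m+\tfrac12m\cdot Jm+S(m,J)\big\}.\tag{3.2}$$

**Lemma 3.1.** *The maximum in (3.1) is attained at $\mu_{J,h'}$ for some field $h'$. The function $S(m,\cdot)$ is smooth, and*
$$S(m,J)=\min_{a\in\mathbb R^n}\log\sum_x\exp\big(\tfrac12(x-m)\cdot J(x-m)+a\cdot(x-m)\big).\tag{3.3}$$

*Proof.* The function of $a$ in (3.3) is coercive and has positive definite Hessian. Its minimizer is therefore unique and depends smoothly on $J$. At the minimizer, the measure proportional to the summand is $\mu_{J,a-Jm}$, and it has mean $m$. The Gibbs variational principle for this measure gives the claims. ∎

**Definition 3.2** (Plefka approximation). Set $S_j(m,J)=\frac1{j!}\partial_\theta^jS(m,\theta J)|_{\theta=0}$, which is homogeneous of degree $j$ in $J$, and
$$F_p(J,h)=\sup_{m\in(-1,1)^n}\Big\{h\cdot m+\tfrac12m\cdot Jm+\sum_{j=0}^pS_j(m,J)\Big\}.$$

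**Remark 3.3.** Adding $\operatorname{diag}(b)$ to $J$ adds $\frac12\sum_ib_iv_i$ to $S$, and leaves $\log Z-F_p$ unchanged. Let $\eta(m_i)$ be the entropy of a spin with mean $m_i$. The first coefficients are [24, 17]
$$S_0=\sum_i\eta(m_i),\qquad S_1=\tfrac12\sum_iJ_{ii}v_i,\qquad S_2=\tfrac12\sum_{i<j}J_{ij}^2v_iv_j,$$
$$S_3=\tfrac23\sum_{i<j}J_{ij}^3m_im_jv_iv_j+\sum_{i<j<l}J_{ij}J_{jl}J_{li}v_iv_jv_l .$$
Thus $F_1$ is the naive mean-field approximation and $F_2$ is the TAP approximation. The formulas for $S_2$ and $S_3$ are used only in Section 5.

## 4 Solution of the problem

### 4.1 Control representation and fundamental relation

Let $\Psi:\mathbb R^n\to\mathbb R$ be smooth, with bounded Hessian, and suppose that $\nabla^2\Psi\preceq\kappa I$ for some $\kappa\in[0,1)$. A control is a progressive process $\alpha$ with $\mathbb E\int_0^1|\alpha_s|^2ds<\infty$. Define
$$X_s^\alpha=W_s+\int_0^s\alpha_{s'}\,ds',\qquad\mathcal J(\alpha)=\mathbb E\Big[\Psi(X_1^\alpha)-\tfrac12\int_0^1|\alpha_s|^2ds\Big],$$
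and $V(s,z)=\log\mathbb Ee^{\Psi(z+W_{1-s})}$. The following is a form of the Boué–Dupuis formula [7].

**Proposition 4.1** (Fundamental relation). *For every control $\alpha$,*
$$\mathcal J(\alpha)=V(0,0)-\tfrac12\mathbb E\int_0^1|\alpha_s-\nabla V(s,X_s^\alpha)|^2ds.\tag{4.1}$$
*The value $V(0,0)$ is attained, and*
$$0\le V(0,0)-\mathcal J(\alpha)\le\frac1{2(1-\kappa)}\,\mathbb E\int_0^1\big|\mathbb E_s\nabla\Psi(X_1^\alpha)-\alpha_s\big|^2ds.\tag{4.2}$$

*Proof.* See Appendix A. ∎

The covariance bound below is known; see [3, 15]. We derive it from the control problem.

**Proposition 4.2** (A priori estimate). *Suppose that the spectrum of $J$ lies in an interval of length $\kappa<1$. Then $\|\operatorname{Cov}\mu_{J,h}\|\le(1-\kappa)^{-1}$ for every $h$. Moreover, for every $m$ and every symmetric $J'$,*
$$S(m,J)\le S(m,J')+\frac{\|J-J'\|_1}{2(1-\kappa)}.\tag{4.3}$$

*Proof.* Adding a multiple of $I$ does not change $\mu_{J,h}$, so for the first claim we may assume $0\preceq J\preceq\kappa I$. Let $\sigma=J^{1/2}$ and $\Phi(z)=\sum_i\log(2\cosh z_i)$. Then $Z(J,h)=\mathbb Ee^{\Phi(h+\sigma W_1)}$ and $0\preceq\nabla^2\Phi\preceq I$.

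Let $\mathcal J_h$ be the reward for $\Psi=\Phi(h+\sigma\,\cdot)$, and let $\alpha$ maximize it. With $Y=\nabla\Phi(h+\sigma X_1^\alpha)$, the first-order condition is $\alpha_s=\sigma\mathbb E_sY$. For $b\in\mathbb R^n$ and any control $\gamma$, Taylor's formula gives
$$\mathcal J_{h+b}(\alpha+\gamma)\le\mathcal J_h(\alpha)+b\cdot\mathbb EY+\tfrac12\mathbb E\Big[\Big|b+\sigma\int_0^1\gamma_sds\Big|^2-\int_0^1|\gamma_s|^2ds\Big].$$
The last term is at most $|b|^2/(2(1-\kappa))$. Maximizing over $\gamma$, we obtain
$$\log Z(J,h+b)\le\log Z(J,h)+b\cdot\mathbb EY+\frac{|b|^2}{2(1-\kappa)}.$$
This bounds the Hessian of $\log Z$ in $h$, which is the covariance. For (4.3), use the maximizer of $S(m,J)$ given by Lemma 3.1 as a competitor for $S(m,J')$. ∎

From here to the end of Section 4.3, we assume
$$\|J\|\le\tfrac18,\qquad m\in(-1,1)^n,\qquad\theta\in[-1,1],$$
and write $t=\|J\|_q^q$, $N=\lfloor q/2\rfloor$ and $\partial=\partial_\theta$. Define $\ell_i(y)=\log(2\cosh y)-m_iy$ and
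$$M_\theta=I-(I+4\theta J)^{-1},\qquad\Psi_{\theta,a}(z)=\sum_i\ell_i\big(a_i+\tfrac12z_i\big)+\tfrac12z\cdot M_\theta z .$$

Apply (3.3) to the positive definite matrix $\frac14I+\theta J$ and linearize the square with a Gaussian vector, as in [3]. The sum in (3.3) becomes $\mathbb E\exp\sum_i\ell_i(a_i+\frac12G_i)$, where $G$ is centered Gaussian with covariance $I+4\theta J$. The law of $G$ has density $\det(I+4\theta J)^{-1/2}e^{z\cdot M_\theta z/2}$ with respect to that of $W_1$. Therefore
$$S(m,\theta J)=c(\theta)+\min_a\log\mathbb Ee^{\Psi_{\theta,a}(W_1)},\qquad c(\theta)=-\tfrac18\sum_iv_i-\tfrac12\log\det(I+4\theta J).\tag{4.4}$$

Since $-I\preceq M_\theta\preceq\frac13I$, Proposition 4.1 applies to $\Psi_{\theta,a}$ with $\kappa=\frac7{12}$. Also,
$$M_0=0,\qquad\partial^jM_\theta=J^jB_{j,\theta}\quad\text{with }\|B_{j,\theta}\|\le C,\quad0\le j\le q.\tag{4.5}$$

**The single-site map.** For a square integrable random vector $g$, put
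$$\Lambda(g)=\sum_i\min_{a_i}\mathbb E\,\ell_i\big(a_i+\tfrac12g_i\big).$$
The minimizer $a_i$ is the unique solution of $\mathbb E\tanh(a_i+\frac12g_i)=m_i$. With this $a_i$, set
$$\psi_i=a_i+\tfrac12g_i,\qquad\varrho_i=\tanh'\psi_i\in(0,1],\qquad\langle Y\rangle_i=\frac{\mathbb E[\varrho_iY]}{\mathbb E\varrho_i},\qquad\mathcal T(g)_i=\tfrac12(\tanh\psi_i-m_i).$$
The vector $\mathcal T(g)$ is centered and is the gradient of $\Lambda$. By the implicit function theorem, its derivative in a direction $\zeta$ is
$$(\mathcal T'(g)\zeta)_i=\tfrac14\varrho_i\big(\zeta_i-\langle\zeta_i\rangle_i\big).$$
For $r\ge1$, Jensen's inequality gives
$$\mathbb E|\varrho_i\langle Y\rangle_i|^r\le\mathbb E[\varrho_i]\,\langle|Y|^r\rangle_i\le\mathbb E|Y|^r.\tag{4.6}$$
This inequality makes our estimates uniform as $m_i\to\pm1$. In particular,
$$|\mathcal T'(g)\zeta|_r\le\tfrac12|\zeta|_r.\tag{4.7}$$

A control $\alpha_s=\mathbb E_s\xi$ has terminal state $g=W_1+P\xi$. In view of (4.2), we look for an approximate solution of
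$$\xi=\mathcal T(g)+M_\theta g,\qquad g=W_1+P\xi.\tag{4.8}$$

**Remark 4.3.** Along the optimal path, $A_s=\nabla^2V(s,X_s)=\mathbb E_s[D_s\xi]$ solves the backward stochastic Riccati equation
$$dA_s=-A_s^2\,ds+d(\text{local martingale}),\qquad A_1=\tfrac14\operatorname{diag}\varrho+M_\theta.$$
As in [12], the terminal value is a multiplication operator plus an interaction. We work with $D_s\xi$, before conditioning, because it obeys the chain rule.

### 4.2 Solvability of the triangular system

**Definition 4.4.** A matrix process $B$ has *order $j\ge1$* if
$$[B]_r\le Ct^{1/r}\quad\text{for every finite }r\ge\max(2,q/j).$$
It has *order $0$* if it is the sum of a process of order $1$ and a process $B'$ with $[B']_\infty\le C$. A random vector $\zeta$ has *order $j\ge0$* if $\zeta\in\mathbb D$, $\mathbb E\zeta=0$, and $D\zeta$ has order $j$. All these bounds are required uniformly in $n,m,J,\theta$.

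We use four rules.

1. Order $j$ implies every lower order.
2. $J^j$ has order $j$, because $\|J\|\le1$.
3. Orders add under matrix products. For $j,j'\ge1$, use Hölder's inequality with exponents $r(j+j')/j$ and $r(j+j')/j'$. For a factor of order $0$, use also the ideal property and rule 1.
4. If $\zeta$ has order $j$, so does $P\zeta$, by (2.3). If $j\ge1$, so does $\operatorname{diag}\zeta$, by (2.1).

**Lemma 4.5.** *Let $g^\theta=\sum_{l=0}^N\theta^lg^{(l)}$, where $g^{(l)}$ has order $l$. Then:*

1. *for $0\le j\le q$, the vectors $\partial^j\mathcal T(g^\theta)$ and $\partial^j(M_\theta g^\theta)$ have order $j$;*
2. *$|\partial^q\Lambda(g^\theta)|\le Ct$.*

*Proof.* The vector $\partial^lg^\theta$ has order $l$, and vanishes for $l>N$. Set
$$\omega_i=\sum_{l=1}^N|\partial^lg_i^\theta|^{1/l},$$
so that $|\partial^lg^\theta_i|\le\omega_i^l$ for all $l\ge1$. If $r\ge q$ and $l\le N$, then $r/l\ge q/l\ge2$. Hence rule 4 gives
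$$\sum_i\mathbb E\,\omega_i^r\le Ct,\qquad r\ge q.\tag{4.9}$$

Fix $i$ and omit it. All moments are finite, so the multiplier $a$ is a smooth function of $\theta$. We claim that
$$|\partial^ja|\le C\langle\omega^j\rangle,\qquad1\le j\le q.$$
Differentiate $\mathbb E\tanh\psi=m$ exactly $j$ times. By Faà di Bruno's formula, $\mathbb E[\varrho\,\partial^j\psi]$ is a linear combination of the terms
$$\mathbb E\big[\tanh^{(b)}(\psi)\,\partial^{j_1}\psi\cdots\partial^{j_b}\psi\big],\qquad b\ge2,\quad j_1+\dots+j_b=j,\quad j_1,\dots,j_b\ge1.$$
There are no such terms for $j=1$. We have $|\tanh^{(b)}|\le C\tanh'$ for $1\le b\le q+1$. By induction, $|\partial^l\psi|\le C(\omega^l+\langle\omega^l\rangle)$ for $1\le l<j$. Dividing by $\mathbb E\varrho$ and using Hölder's inequality for $\langle\cdot\rangle$, we get $|\langle\partial^j\psi\rangle|\le C\langle\omega^j\rangle$. The claim follows, since $\partial^ja=\langle\partial^j\psi\rangle-\frac12\langle\partial^jg^\theta\rangle$.

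A second use of Faà di Bruno's formula yields
$$|\partial^j\tanh\psi|+|\partial^j\varrho|\le C\varrho\,\big(\omega^j+\langle\omega^j\rangle\big),\qquad1\le j\le q.\tag{4.10}$$

We prove (1). By (4.6), (4.9) and (4.10), $|\partial^j\varrho|_r^r\le Ct$ whenever $j\ge1$ and $jr\ge q$. Thus $\operatorname{diag}(\partial^j\varrho)$ has order $j$. This also holds for $j=0$, because $0<\varrho_i\le1$. Since $a$ is deterministic,
$$D\mathcal T(g^\theta)=\tfrac14\operatorname{diag}(\varrho)\,Dg^\theta.$$
Each $\partial^j\mathcal T(g^\theta)$ is a smooth function of $g^{(0)},\dots,g^{(N)}$ whose derivatives have polynomial growth. So it lies in $\mathbb D$, and $D$ commutes with $\partial$. It is centered, and Leibniz's formula with rule 3 shows that it has order $j$. The assertion for $M_\theta g^\theta$ follows in the same way from (4.5).

We prove (2). Since $\partial\Lambda(g^\theta)=\mathbb E[\mathcal T(g^\theta)\cdot\partial g^\theta]$,
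$$\partial^q\Lambda(g^\theta)=\sum_{l=1}^N\binom{q-1}{l-1}\mathbb E\big[\partial^{q-l}\mathcal T(g^\theta)\cdot\partial^lg^\theta\big].$$
Here $q-l\ge1$. By (4.10), site $i$ contributes at most $C\,\mathbb E[\varrho_i]\langle\omega_i^q\rangle_i\le C\,\mathbb E\omega_i^q$. We conclude by (4.9). ∎

#### 4.2.1 Solvability of the diagonal equation

**Proposition 4.6.** *The equation $\xi^{(0)}=\mathcal T(W_1+P\xi^{(0)})$ has a unique square integrable solution. It is centered and lies in $\mathbb D$. The process $D\xi^{(0)}$ is diagonal, and $[D\xi^{(0)}]_\infty\le\frac13$.*

*Proof.* By (2.3) and (4.7), the right side is a contraction for $|\cdot|_2$. Start the Picard iteration at $0$. If an iterate $\xi$ has a diagonal derivative bounded by $\frac13$, then the next iterate has derivative $\frac14\operatorname{diag}(\varrho)(I+DP\xi)$, which has the same two properties.

An $L^2$-convergent sequence with derivatives bounded in $L^2$ has its limit in $\mathbb D^{1,2}$, and the derivatives converge weakly [23, Lemma 1.2.3]. The two properties define a closed convex set, so they pass to the limit. Finally, $\xi^{(0)}$ and its derivative are bounded, so $\xi^{(0)}\in\mathbb D$. ∎

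We put $g^{(0)}=W_1+P\xi^{(0)}$, so that $[Dg^{(0)}]_\infty\le\frac43$.

#### 4.2.2 Solvability of the equations for the corrections

**Proposition 4.7.** *There are vectors $\xi^{(j)}$ of order $j$, $1\le j\le N$, with the following property. Set $\xi^\theta=\sum_{j=0}^N\theta^j\xi^{(j)}$ and $g^\theta=W_1+P\xi^\theta$. Then the defect in (4.8),*
$$E^\theta=\mathcal T(g^\theta)+M_\theta g^\theta-\xi^\theta,$$
*satisfies $|E^\theta|_2^2\le Ct|\theta|^q$.*

*Proof.* Write $g^{(j)}=P\xi^{(j)}$ for $j\ge1$, and let $\mathcal L=\mathcal T'(g^{(0)})P$. Since $M_0=0$, the coefficient of $\theta^j$ in the Taylor expansion of $E^\theta$ vanishes exactly when
$$\xi^{(j)}=\mathcal L\xi^{(j)}+b^{(j)}.\tag{4.11}$$
Here $b^{(j)}$ is the $j$-th Taylor coefficient of $\mathcal T(g^\theta)+M_\theta g^\theta$, computed with $g^{(j)},\dots,g^{(N)}$ replaced by $0$. By induction and Lemma 4.5, $b^{(j)}$ has order $j$.

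*Step 1: solution of (4.11).* For $\zeta\in\mathbb D$ and $\chi=P\zeta$, the chain rule gives
$$D\mathcal L\zeta=\tfrac14\operatorname{diag}(\varrho)\,D\chi+\tfrac18\operatorname{diag}\big(\tanh''(\psi_i)(\chi_i-\langle\chi_i\rangle_i)\big)\,Dg^{(0)}.$$
Using $|\tanh''|\le2\tanh'$, (2.3), (4.6) and (4.7), we obtain
$$[D\mathcal L\zeta]_r\le\tfrac14[D\zeta]_r+\tfrac23|\zeta|_r,\qquad|\mathcal L\zeta|_r\le\tfrac12|\zeta|_r.$$
So $\mathcal L$ contracts the norm $[D\zeta]_r+4|\zeta|_r$ by the factor $\frac23$, for every finite $r\ge2$. Its range consists of centered vectors. Hence $\xi^{(j)}=\sum_{l\ge0}\mathcal L^lb^{(j)}$ solves (4.11), and it has order $j$ by (2.1).

*Step 2: the defect.* The derivatives of $E^\theta$ up to order $N$ vanish at $\theta=0$. By Lemma 4.5, $\partial^{N+1}E^\theta$ has order $N+1\ge q/2$. We may therefore take $r=2$ in Definition 4.4, and (2.1) gives $|\partial^{N+1}E^\theta|_2\le C\sqrt t$. Taylor's formula yields $|E^\theta|_2^2\le Ct|\theta|^{2N+2}\le Ct|\theta|^q$. ∎

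### 4.3 Verification theorem

**Theorem 4.8.** *If $\|J\|\le\frac18$, then for all $m\in(-1,1)^n$ and $|\theta|\le1$,*
$$\Big|S(m,\theta J)-\sum_{j=0}^p\theta^jS_j(m,J)\Big|\le C|\theta|^q\|J\|_q^q.$$

*Proof.* Use the control $\alpha_s=\mathbb E_s\xi^\theta$, whose terminal state is $g^\theta$, and put
$$f(\theta)=c(\theta)+\Lambda(g^\theta)+\tfrac12\mathbb E[g^\theta\cdot M_\theta g^\theta]-\tfrac12\mathbb E[\xi^\theta\cdot P\xi^\theta].$$

*Step 1: comparison with $f$.* For every $a$, the reward of $\alpha$ for $\Psi_{\theta,a}$ is at least $f(\theta)-c(\theta)$. Equality holds when $a$ is the minimizer in $\Lambda(g^\theta)$. For that $a$, we have $\nabla\Psi_{\theta,a}(g^\theta)=\xi^\theta+E^\theta$. Hence (4.2), (4.4) and Proposition 4.7 give
$$0\le S(m,\theta J)-f(\theta)\le\tfrac65|E^\theta|_2^2\le Ct|\theta|^q.\tag{4.12}$$

*Step 2: $|\partial^qf|\le Ct$.* For $c$, this follows by diagonalizing $J$. For $\Lambda$, it is Lemma 4.5(2).

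The last term of $f$ is a polynomial of degree at most $2N\le q$. Its $q$-th derivative vanishes unless $2N=q$, and in that case it is bounded by $C|\xi^{(N)}|_2^2\le Ct$.

The remaining term is half the sum of $\theta^{j+l}\,\mathbb E[g^{(j)}\cdot M_\theta g^{(l)}]$ over $0\le j,l\le N$. When it is differentiated $q$ times, at least $e=q-j-l\ge0$ derivatives fall on $M_\theta$. By (4.5) and (2.2), every resulting term is bounded by
$$C\,[Dg^{(j)}]_{q/j}\,\|J^e\|_{q/e}\,[Dg^{(l)}]_{q/l}\le C\,t^{j/q}\,t^{e/q}\,t^{l/q}=Ct.$$
Here $q/0=\infty$, and we used $[Dg^{(0)}]_\infty\le\frac43$ and $q/j,q/l\ge2$.

*Step 3: conclusion.* By (4.12) and Step 2, $S(m,\theta J)$ is within $Ct|\theta|^q$ of the Taylor polynomial of $f$ of degree $p$. Letting $\theta\to0$ identifies this polynomial with $\sum_{j\le p}\theta^jS_j(m,J)$. ∎

Dividing by $|\theta|^q$, letting $\theta\to0$ and using homogeneity, we obtain for every symmetric $J$
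$$|S_j(m,J)|\le C_j\|J\|_j^j,\qquad j\ge1.\tag{4.13}$$
The case $j=1$ follows directly from the formula for $S_1$. In particular, $F_p$ is finite.

### 4.4 The expansion at every temperature

Now $J$ is any symmetric matrix, and $t=\|J\|_q^q$. Let $J^{[\delta]}$ be obtained from $J$ by replacing its eigenvalues of modulus larger than $\delta$ by $0$. Put $J^\circ=J^{[1/8]}$.

**Lemma 4.9.** *For every $m\in(-1,1)^n$, we have $\big|S(m,J^\circ)-\sum_{j=0}^pS_j(m,J)\big|\le Ct$.*

*Proof.* Fix $\delta>0$, and let $K=J^{[2\delta]}/(16\delta)$ and $K'=J^{[\delta]}/(16\delta)$. Both have operator norm at most $\frac18$. At most $t\delta^{-q}$ eigenvalues of $J$ exceed $\delta$ in modulus, so
$$\|K-K'\|_1+\|K\|_q^q+\|K'\|_q^q\le Ct\delta^{-q}.$$
By (4.3), used in both directions, and Theorem 4.8, the polynomial
$$\sum_{j=1}^p\theta^j\big(S_j(m,K)-S_j(m,K')\big)$$
is bounded by $Ct\delta^{-q}$ on $[-1,1]$. Its coefficients then satisfy a bound of the same form. By homogeneity,
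$$|S_j(m,J^{[2\delta]})-S_j(m,J^{[\delta]})|\le Ct\,\delta^{j-q},\qquad1\le j\le p.$$
Since $j<q$, we may sum over $\delta=2^l/8$, $l\ge0$, and get $|S_j(m,J)-S_j(m,J^\circ)|\le Ct$. It remains to apply Theorem 4.8 to $J^\circ$. ∎

**Theorem 4.10.** *The inequalities (1.1) hold for all $p\ge1$, $n$, $J$, $h$ and $\varepsilon\in(0,\frac14]$, with the last term read as $0$ when $k=0$. In particular, if $\|J\|_q^q\le t$ for some $t>0$, then*
$$|\log Z(J,h)-F_p(J,h)|\le C_p\,t\log(2+n/t).\tag{4.14}$$

*Proof.* We first take $t=\|J\|_q^q$.

*Step 1: lower bound.* We have $\|J-J^\circ\|_1\le8^pt$. So (4.3) gives $S(m,J^\circ)\le S(m,J)+Ct$. The lower bound follows from (3.2) and Lemma 4.9.

*Step 2: the bulk.* Let $J'$ be the spectral part of $J$ with eigenvalues in $[-\varepsilon/2,1-\varepsilon]$. Let $J^+=\sum_{l=1}^k\lambda_lu_lu_l^\top$ be the part with eigenvalues above $1-\varepsilon$, where the $u_l$ are orthonormal. Then $J\preceq J'+J^+$.

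The difference $J'-J^\circ$ involves only eigenvalues of modulus above $\varepsilon/2$, so $\|J'-J^\circ\|_1\le(2/\varepsilon)^pt$. By (4.3) with $\kappa=1-\varepsilon/2$ and Lemma 4.9,
$$S(m,J')\le\sum_{j=0}^pS_j(m,J)+C\varepsilon^{-q}t.\tag{4.15}$$

*Step 3: the large eigenvalues.* Let $x$ have law $\mu=\mu_{J,h}$. Observe
$$z_l=\sqrt{\lambda_l}\,u_l\cdot x+\gamma_l,\qquad1\le l\le k,$$
where the $\gamma_l$ are standard Gaussians, independent of each other and of $x$. Let $\mu_z$ be the conditional law of $x$ given $z$. It has full support, so its mean $m_z$ lies in $(-1,1)^n$.

Let $\mathcal I=\operatorname{Ent}(\mu)-\mathbb E\operatorname{Ent}(\mu_z)$ be the mutual information. Differential entropy is subadditive, and it is maximized by Gaussian laws at fixed second moment. Therefore
$$\mathcal I\le\tfrac12\sum_{l=1}^k\log\big(1+\lambda_l\mathbb E(u_l\cdot x)^2\big)\le\tfrac12\sum_{l=1}^k\lambda_l+\frac k2\log\Big(1+\frac nk\Big).$$
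The second inequality uses $1+\lambda b\le e^\lambda(1+b)$, the concavity of the logarithm, and $\sum_l(u_l\cdot x)^2\le n$.

The conditional mean estimates $\sqrt{\lambda_l}\,u_l\cdot x$ at least as well as $z_l$ does. Hence $\mathbb E\operatorname{Tr}(J^+\operatorname{Cov}\mu_z)\le k$. It follows that
$$\begin{aligned}\log Z&=\mathcal I+\mathbb E\big[h\cdot m_z+\tfrac12m_z\cdot Jm_z+\operatorname{Ent}(\mu_z)+\tfrac12\operatorname{Tr}(J\operatorname{Cov}\mu_z)\big]\\&\le\mathcal I+\tfrac k2+\sup_m\big\{h\cdot m+\tfrac12m\cdot Jm+S(m,J')\big\}.\end{aligned}$$
Since $\lambda_l>\frac34$, we have $k+\sum_l\lambda_l\le Ct$. Together with (4.15), this proves (1.1).

Finally, for any $t\ge\|J\|_q^q$ we have $k\le(1-\varepsilon)^{-q}t$, and $y\mapsto y\log(1+n/y)$ is increasing. Thus
$$|\log Z-F_p|\le C\varepsilon^{-q}t+\tfrac12(1-\varepsilon)^{-q}\,t\log(1+n/t),\tag{4.16}$$
which gives (4.14). ∎

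**Theorem 4.11** (Optimality). *Let $\mathcal E_p(n,t)$ be the supremum of $|\log Z-F_p|$ over all $h\in\mathbb R^n$ and all symmetric $J$ with $\|J\|_q^q\le t$. For each $p\ge1$,*
$$\frac{\mathcal E_p(n,t)}{t\log(n/t)}\longrightarrow\frac12\qquad\text{as }t\to\infty\text{ and }n/t\to\infty.$$
*The limit is unchanged if we require $h=0$ and $J_{ii}=0$ for all $i$.*

*Proof.* The upper bound follows from (4.16), since $\varepsilon$ is arbitrary. The lower bound is proved in Appendix B. ∎

**Remark 4.12.** We do not track the growth of $C_p$, and we make no claim that the Plefka series converges. The results are informative when $\|J\|_q^q=o(n)$, which excludes the Sherrington–Kirkpatrick scaling.

## 5 Applications

In this section, constants may also depend on the parameters $\beta$ and $b$ introduced below.

### 5.1 Graphs of large degree

Let $J$ be supported on the edges of a graph of maximal degree at most $\Delta$, where $\Delta\ge2$, and suppose that $|J_{ij}|\le\beta/\Delta$. The signs and the field are arbitrary. Since $\|J\|_2^2\le\beta^2n/\Delta$, (4.14) gives
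$$0\le\frac{\log Z-F_1}n\le C\,\frac{\log\Delta}\Delta.$$
This rate is attained, for $\beta=1$, by disjoint copies of the critical Curie–Weiss model on $\Delta+1$ sites; see Remark B.1.

Suppose in addition that any two distinct sites have at most $b$ common neighbors. Then at most $(1+b)\Delta^2$ closed walks of length four start at each site, so $\|J\|_4^4\le Cn/\Delta^2$. There are at most $bn\Delta$ triangles, so $|S_3|\le Cn/\Delta^2$ by Remark 3.3. Taking $p=3$ in (4.14), we find that the TAP approximation captures the whole correction of order $1/\Delta$:
$$\frac{|\log Z-F_2|}n\le C\,\frac{\log\Delta}{\Delta^2}.$$

### 5.2 The $1/d$ expansion on the cubic lattice

Consider nearest-neighbor couplings on $(\mathbb Z/L\mathbb Z)^d$, $L\ge3$, with $|J_{ij}|\le\beta/(2d)$ and an arbitrary field.

A closed walk of length $2q$ uses each of its coordinate directions at least twice. So at most $Cd^q$ such walks start at a given site, and $\|J\|_{2q}^{2q}\le Cnd^{-q}$. By the Cauchy–Schwarz inequality, $\|J\|_q^q\le Cnd^{-q/2}$. For $\varepsilon=\frac14$ we also have $k\le Cnd^{-q}$, and $k\log(1+n/k)\le\sqrt{kn}$. Hence (1.1) gives, for every $p\ge1$,
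$$\frac{|\log Z-F_p|}n\le C\,d^{-(p+1)/2}.$$
The bound is uniform in the volume, the signs and the field. This justifies the variational $1/d$ expansion of [17], in the above scaling of the couplings, to all orders and at every temperature.

For example, take $J_{ij}=\beta/(2d)\ge0$ on all edges and a constant field $h$. The inequalities $2m_im_j\le m_i^2+m_j^2$ and $2v_iv_j\le v_i^2+v_j^2$ reduce the supremum in $F_2$ to constant $m$. Two distinct sites have at most two common neighbors, so $|S_3|\le Cn/d^2$. The case $p=3$ yields
$$\frac{\log Z}n=\max_{|m|\le1}\Big\{hm+\frac\beta2m^2+\eta(m)+\frac{\beta^2}{8d}(1-m^2)^2\Big\}+O(d^{-2}).$$
This holds uniformly for $\beta$ in bounded sets, including across the phase transition.

## A Proof of Proposition 4.1

Since $\kappa<1$, dominated convergence shows that $V$ and $\nabla V$ are continuous on $[0,1]\times\mathbb R^n$. For $s<1$, the function $V$ is smooth and solves
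$$\partial_sV+\tfrac12\operatorname{Tr}\nabla^2V+\tfrac12|\nabla V|^2=0,\qquad V(1,\cdot)=\Psi.$$

Let $\pi$ be the probability measure with density proportional to $\exp\big(\Psi(y)-|y-z|^2/(2(1-s))\big)$. Then
$$\nabla^2V(s,z)=\mathbb E_\pi\nabla^2\Psi+\operatorname{Cov}_\pi(\nabla\Psi).$$
The measure $\pi$ is $(1-\kappa)$-strongly log-concave. The Brascamp–Lieb inequality therefore gives $\operatorname{Var}_\pi\varphi\le(1-\kappa)^{-1}\mathbb E_\pi|\nabla\varphi|^2$. Since $\nabla\Psi$ is Lipschitz, $\nabla^2V$ is bounded. In particular, $\nabla V$ has linear growth.

By Itô's formula,
$$\mathbb E\Psi(X_1^\alpha)=V(0,0)+\mathbb E\int_0^1\big(\alpha_s\cdot\nabla V-\tfrac12|\nabla V|^2\big)(s,X_s^\alpha)\,ds,$$
and completing the square gives (4.1). The equation $dX_s=\nabla V(s,X_s)\,ds+dW_s$ has Lipschitz drift. Its solution defines a control that attains $V(0,0)$.

For controls $\alpha$ and $\gamma$, the bound $\nabla^2\Psi\preceq\kappa I$ gives
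$$\mathcal J(\alpha+\gamma)\le\mathcal J(\alpha)+\mathbb E\int_0^1\Big(\big(\mathbb E_s\nabla\Psi(X_1^\alpha)-\alpha_s\big)\cdot\gamma_s-\frac{1-\kappa}2|\gamma_s|^2\Big)ds.$$
Maximizing over $\gamma$ proves (4.2). ∎

## B Proof of Theorem 4.11

We construct blocks whose mean-field functional is almost constant on a sphere of near-maximizers. Fix an integer $r\ge2$ and a number $\beta>1$. In this appendix, constants may depend on $p,r,\beta$.

*Step 1: one block.* We use the following theorem of Bondarenko, Radchenko and Viazovska [6]. There is a constant $c_r$ such that, for all positive integers $\tau$ and $\nu\ge c_r\tau^{r-1}$, the unit sphere of $\mathbb R^r$ contains $\nu$ points over which every polynomial of degree at most $\tau$ has the same average as over the sphere.

For large $\nu$, take the largest admissible $\tau$, and let $w_1,\dots,w_\nu$ be these points multiplied by $\sqrt r$. Then $\frac1\nu\sum_iw_iw_i^\top=I_r$. So the matrix $J_{ij}=\frac\beta\nu w_i\cdot w_j$ has $r$ eigenvalues equal to $\beta$, and its other eigenvalues vanish. Take $h=0$ and set
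$$\Xi(z)=\sum_i\log\big(2\cosh(w_i\cdot z)\big)-\frac{\nu|z|^2}{2\beta},\qquad z\in\mathbb R^r.$$
Then
$$Z=\Big(\frac\nu{2\pi\beta}\Big)^{r/2}\int_{\mathbb R^r}e^{\Xi(z)}dz,\qquad F_p\le\max\Xi+C.\tag{B.1}$$
The identity is a Gaussian integral. For the inequality, (4.13) bounds $S_1,\dots,S_p$ by $C$. We then write $\frac12m\cdot Jm=\max_z\{\sum_im_i\,w_i\cdot z-\nu|z|^2/(2\beta)\}$ and optimize over $m$ first.

*Step 2: the error of one block.* Let $U$ be uniform on the unit sphere, and put
$$\phi(\rho)=\mathbb E\log\big(2\cosh(\sqrt r\,\rho\,U_1)\big)-\frac{\rho^2}{2\beta}.$$
The first-order conditions show that the maximizers of $\Xi(z)$ and of $\phi(|z|)$ satisfy $|z|\le\beta\sqrt r$.

By Jackson's theorem, the smooth function $\log\cosh$ can be approximated on any fixed interval by a polynomial of degree $\tau$, with error $O(\tau^{-(r-1)})=O(1/\nu)$. The averaging property of the $w_i$ therefore gives
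$$|\Xi(z)-\nu\phi(|z|)|\le C\qquad\text{for }|z|\le\beta\sqrt r+1.$$

Since $\phi'(0)=0$ and $\phi''(0)=1-1/\beta>0$, the function $\phi$ attains its maximum at some $\rho_*>0$. Hence $\Xi\ge\max\Xi-C$ on the shell $\big||z|-\rho_*\big|\le\nu^{-1/2}$, whose volume is at least $\nu^{-1/2}/C$. By (B.1),
$$\log Z-F_p\ge\frac{r-1}2\log\nu-C.\tag{B.2}$$

Now remove the diagonal $\frac{\beta r}\nu I$ of $J$. By Remark 3.3, (B.2) is unchanged. For large $\nu$, the new matrix satisfies
$$\|J\|_q^q\le r\beta^q+\nu(\beta r/\nu)^q\le r\beta^q+1.$$

*Step 3: many blocks.* Take $b=\lfloor t/(r\beta^q+1)\rfloor$ disjoint blocks of size $\nu=\lfloor n/b\rfloor\ge n/t$, and leave the remaining spins uncoupled. The full matrix satisfies $\|J\|_q^q\le t$. The quantity $\log Z$ is additive over blocks, and so is $F_p$, by (3.3). Uncoupled spins contribute no error. Therefore
$$\liminf\frac{\mathcal E_p(n,t)}{t\log(n/t)}\ge\frac{r-1}{2(r\beta^q+1)}.$$
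Letting $\beta\downarrow1$ and $r\to\infty$ completes the proof. ∎

**Remark B.1.** Formula (B.1) also holds for $r=1$, $w_i=1$ and $\beta=1$, which is the critical Curie–Weiss model. Since $-z^4/12\le\log\cosh z-z^2/2\le0$, it gives $\log Z-F_p\ge\frac14\log\nu-C$. Taking $\nu=\Delta+1$ gives the example used in Section 5.1.
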